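\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ok}{\overline{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\ch}{ch}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Degree and irregularity of regular del Pezzo surfaces]
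{The degree and the irregularity of\\ regular del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14J26, 14J45, 14G17, 14D06}

\keywords{Del Pezzo surfaces, imperfect fields, irregularity,
geometrically non-reduced varieties, del Pezzo fibrations}


\begin{abstract}
We determine, in every characteristic, the pairs $(K_X^2,h^1(\O_X))$ that
are realized by regular del Pezzo surfaces $X$ over arbitrary fields, and
hence by the generic fibres of del Pezzo fibrations with smooth total space.
\end{abstract}

\maketitle

\section*{Introduction}
\noindent
A smooth del Pezzo surface $X$ has degree $K_X^2\leq 9$ and irregularity
$q=h^1(\O_X)=0$. In positive characteristic the minimal model program asks
for more than smooth surfaces, because the generic fibre of a morphism of
smooth varieties is regular but need not be smooth. One is led to the
\textit{regular del Pezzo surfaces}, that is, to the regular projective
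surfaces $X$ over a field $k=H^0(X,\O_X)$ such that $-K_X$ is ample.

Schr\"oer~\cite{Sc} found weak del Pezzo surfaces of positive irregularity
in characteristic two. Answering a question of Koll\'ar, Maddock~\cite{Ma}
then constructed regular del Pezzo surfaces with $q=1$ and
$K_X^2\in\{1,2\}$. His work raised the problem of deciding which pairs
$(K_X^2,q)$ occur.

Patakfalvi and Waldron~\cite{PW} proved that in characteristic $p\geq5$ the
surfaces are geometrically normal, and so only the classical pairs appear.
For $p=2$ and $p=3$ they listed the candidates for the normalization of
$(X\otimes_k\ok)_{\mathrm{red}}$. Bernasconi and Martin~\cite{BM} showed that
an irregular surface which is geometrically integral has $p=2$ and $q=1$.
For geometrically non-reduced surfaces, Tanaka~\cite{T2} bounded the
invariants in terms of $[k:k^p]$. He has recently shown, using
$\alpha_{\mathcal L}$-torsors, that regular del Pezzo surfaces are unbounded
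when the base field is allowed to vary~\cite{T3}.

\medskip
In this paper we solve the problem completely (see Theorem~\ref{E1}). Besides
the nine classical pairs $(1,0),\dots,(9,0)$, the pairs $(K_X^2,q)$ that
occur are exactly
\[
\begin{array}{ll}
(3^{m+1},\,3^m+1) & \text{if } p=3,\\[1mm]
(12,0),\ \ (16,0),\ \ (2^m,1),\ \ (2^{m+1},\,2^m+1),\ \ (2^{m+2},\,2^m+1)
& \text{if } p=2,
\end{array}
\]
where $m$ runs through the non-negative integers. The main point is that
there are no others. In view of \cite{T3}, we claim no priority for the
existence of surfaces with large invariants.

The proof follows the bundle of absolute differentials of $X$ through the
normalized base changes to $k^{1/p}$ and $k^{1/p^2}$. The behavior of its
first Chern class is described by the canonical bundle formula of \cite{PW},
\cite{T1} and \cite{JW}, which we recall in Section~\ref{A} and apply in
Section~\ref{B}. The new step is an estimate of the second Chern class that
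remains valid when the intermediate surfaces are singular. It leaves only
four values for the ratio $\chi(\O_X)/K_X^2$ of a geometrically non-reduced
irregular surface (see Theorem~\ref{C3}). In Section~\ref{D} we construct the
first member of each series, except for Maddock's surface of degree one, and
a covering that multiplies $K_X^2$ and $\chi(\O_X)$ by $p$. This covering
generates the series, and it also reduces the classification to the
geometrically non-reduced case.

\section{Regular surfaces under inseparable base field extensions}
\label{A}
\noindent
We first collect the facts on base field extensions that we need. Apart from
the presentation, Proposition~\ref{A2} is known (cf.\ \cite{PW}, \cite{T1},
\cite{JW}). We give the proof because we will use the sheaves that occur in it.

Let $X$ be a regular projective surface over a field $k=H^0(X,\O_X)$ of
characteristic $p>0$. Degrees and dimensions on $X$ are taken over $k$. The
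surface descends to a finitely generated subfield of $k$, and regularity is
preserved by this descent and by separable algebraic extensions. As these
operations do not change $K_X^2$, $h^i(\O_X)$ or the ampleness of $-K_X$, we
assume in Sections~\ref{A}--\ref{C} that $k$ is the separable closure of a
finitely generated field. We write $[k:k^p]=p^r$.

The letter $F$ stands for the absolute Frobenius morphism, and $\Om_Z$ for
the sheaf of differentials of a scheme $Z$ over $\FF_p$. As $X$ is regular,
$\Om_X$ is locally free of rank $r+2$. If $\cI$ is the ideal of $X$ in a
projective space $P$ over $k$, then by comparing ranks we see that
\[
0\longrightarrow\cI/\cI^2\longrightarrow\Om_{P/k}|_X\oplus\O_X^r
\longrightarrow\Om_X\longrightarrow0
\]
is exact. So $\Om_X$ has the Chern classes of the virtual cotangent bundle of
the local complete intersection $X$. In particular $\det\Om_X=\O_X(K_X)$, and
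the Riemann--Roch theorem \cite[Corollary~18.3.1]{F} gives Noether's formula
\begin{equation}\label{noether}
12\,\chi(\O_X)=K_X^2+c_2(\Om_X)=\tfrac32\,K_X^2-\ch_2(\Om_X),
\end{equation}
where $\ch_2=\frac12c_1^2-c_2$.

Let $A\subseteq B$ be a finite extension of noetherian local rings with
$B^p\subseteq A$. Elements $w_1,\dots,w_\rho$ of $B$ form a
\textit{$p$-basis} over $A$ if
\[
B=A[W_1,\dots,W_\rho]/(W_1^p-w_1^p,\dots,W_\rho^p-w_\rho^p).
\]
In this case $\Om_{B/A}$ is free with basis $dw_1,\dots,dw_\rho$. By a theorem
of Kimura and Niitsuma~\cite{KN}, a $p$-basis exists whenever $A$ and $B$ are
regular. In characteristic two we need the following variant.

\begin{lem}\label{A1}
Let $p=2$. If $A$ is regular and $B$ is a complete intersection, then $B$ has
a $2$-basis over $A$.
\end{lem}
\begin{proof}
As $B$ is Cohen--Macaulay, it is free over $A$, and
$\overline B:=B/\mathfrak m_AB$ is an artinian complete intersection. Let
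$w_1,\dots,w_s\in B$ lift a $2$-basis of the residue field $\kappa$ of $B$
over that of $A$. As their squares lie in $A$, they generate a coefficient
field of $\overline B$. Let $w_{s+1},\dots,w_\rho\in\mathfrak m_B$ lift a
minimal system of generators of the maximal ideal of $\overline B$. Then
$\overline B=\kappa[[W_{s+1},\dots,W_\rho]]/I$, where $I$ is generated by
$\rho-s$ elements and is contained in the square of the maximal ideal
$\mathfrak n$. For $j>s$ we have $w_j^2\in\mathfrak m_A$, and so
$W_j^2\in I$. These $\rho-s$ elements are independent modulo $\mathfrak n^3$,
hence modulo $\mathfrak nI$, and therefore generate $I$. Thus the square-free
monomials in $w_1,\dots,w_\rho$ form a basis of $\overline B$ over
$A/\mathfrak m_A$, and consequently a basis of $B$ over $A$.
\end{proof}

Let $f:Z'\to Z$ be a finite surjective morphism of regular surfaces over $k$
with $\O_{Z'}^p\subseteq\O_Z$. Then $\cA:=\Om_{Z'/Z}$ is locally free, and
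there is an exact sequence
\begin{equation}\label{four}
0\longrightarrow F^*\cA\longrightarrow f^*\Om_Z\longrightarrow\Om_{Z'}
\longrightarrow\cA\longrightarrow0
\end{equation}
whose first map sends $1\otimes db$ to $1\otimes d(b^p)$ (cf.\ \cite{E}).
Indeed, in terms of a local $p$-basis the kernel of the middle map is
generated by the $\rho$ elements $d(w_j^p)$. They are independent because
$\Om_Z$ and $\Om_{Z'}$ have the same rank.

We denote by $L$ the function field of $X$, and define
\[
k_i:=k^{1/p^i}\quad\text{and}\quad L_i:=L\,k_i\subseteq L^{1/p^i}.
\]
The field $k_i$ is algebraically closed in $L^{1/p^i}$, and hence in $L_i$.
Up to isomorphism, the function fields $L_i|k_i$ are the iterated Frobenius
pullbacks of $L|k$, which serve in \cite{BS} and \cite{SS} to analyze regular
curves and in \cite{T1} to analyze varieties of higher dimension.

Let $X_i$ be the normalization of $X$ in $L_i$, and let $Y$ be the
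normalization of $(X\otimes_k\ok)_{\mathrm{red}}$. All these schemes are
homeomorphic to $X$. Since $Y$ is defined over a finite extension of $k$,
there is a smallest integer $n\geq0$ such that $X_n$ is geometrically normal
over $k_n$. Then $Y=X_n\otimes_{k_n}\ok$. We write $f:Y\to X$ for the natural
morphism, and set
\[
[L_i:L_{i-1}]=p^{\rho_i},\qquad
p^\eps:=\frac{[k_n:k]}{[L_n:L]}=\prod_{i=1}^np^{\,r-\rho_i}.
\]
The integer $\eps\geq0$ is the \textit{thickening exponent} of \cite{T1}. It
depends only on $L|k$. If $\rho_1=r$, then $L|k$ is separable by Mac\,Lane's
criterion, and so $\eps=0$. By the projection formula, each polynomial
$\alpha$ of degree two in Chern classes of vector bundles on $X$ satisfies
\begin{equation}\label{degree}
\deg_k\alpha=p^\eps\,\deg_{\ok}f^*\alpha .
\end{equation}

Let $U\subseteq X$ be the complement of a finite set of closed points, chosen
so that over $U$ the surfaces $X_0,\dots,X_n$ are regular and $X_n$ is smooth
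over $k_n$. For $1\leq i\leq n$ the sheaf
\[
\cA_i:=\Om_{X_i/X_{i-1}}
\]
is locally free of rank $\rho_i$ over $U$. We choose a $p$-basis
$c_{i1},\dots,c_{i\rho_i}$ of $L_i|L_{i-1}$ consisting of elements of $k_i$.
The section $dc_{i1}\wedge\dots\wedge dc_{i\rho_i}$ of $\det\cA_i$ defines an
effective divisor over $U$. By pulling it back and taking the closure we
obtain an effective Weil divisor $C_i$ on $Y$.

\begin{prop}\label{A2}
Assume that $n\geq1$.
\begin{enumerate}
\item[(i)] The divisors $C_1,\dots,C_n$ are non-zero, and
\[
f^*K_X\sim K_Y+(p-1)(C_1+\dots+C_n).
\]
\item[(ii)] The divisor $p\,C_1$ is Cartier.
\item[(iii)] If $\eps>0$, then there is an element $c\in k_1$ such that in
$\Om_{L_1/L}$ the differential $dc$ is not a $k_1$-linear combination of the
$dc_{1j}$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that for each $c\in k_i$ the differential $dc\in\Om_{L_i/L_{i-1}}$ is
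a $k_i$-linear combination of the $dc_{ij}$. Then $k_i$ is stable under the
derivations $\partial/\partial c_{ij}$ of $L_i|L_{i-1}$. We expand an element
of $k_i$ in the monomials of the $p$-basis. By differentiating and
subtracting the leading terms successively, we see that all its coefficients
belong to $k_i\cap L_{i-1}=k_{i-1}$. Thus $\rho_i=r$. For $i=1$ this
proves (iii).

If $C_i=0$, then the $dc_{ij}$ form a basis of $\cA_i$ over $U$. As the
regular functions on the preimage of $U$ in $X_i$ belong to $k_i$, the
preceding argument gives $\rho_i=r$. Hence over $U$ the morphism
$X_i\to X_{i-1}\otimes_{k_{i-1}}k_i$, which is finite, radicial and
unramified, is a closed immersion of flat $X_{i-1}$-schemes of the same
degree, that is, an isomorphism. Since geometric regularity can be tested
with the extension $k_i=k_{i-1}^{1/p}$ (see \cite[Theorem~28.7]{Mat}), the
normal surface $X_{i-1}$ is smooth outside a finite set. So it is
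geometrically normal, which contradicts the minimality of $n$. The formula in
(i) follows by taking determinants in \eqref{four}.

Let $\cN\subseteq\Om_X$ be the saturation of the subsheaf generated by the
differentials of the elements of $k$. It is reflexive, hence locally free, and
outside a finite set it is a subbundle. Outside a finite set its pullback to
$X_1$ coincides with $F^*\cA_1$, because both are subbundles of the pullback
of $\Om_X$ whose generic fibre is spanned by the $d(c^p)$ with $c\in k_1$.
Thus $\O_Y(p\,C_1)\cong f^*\det\cN$, which proves (ii).
\end{proof}

\section{The normalized geometric model of a del Pezzo surface}
\label{B}
\noindent
From now on $X$ is a regular del Pezzo surface. As $H^2(X,\O_X)=0$ by duality,
we have $\chi(\O_X)=1-q$. We consider the ample Cartier divisor
$H:=-f^*K_X$ and the two integers
\[
\de:=H^2\quad\text{and}\quad\theta:=H^2+c_2(f^*\Om_X).
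\]
By \eqref{noether} and \eqref{degree} they satisfy
\begin{equation}\label{basic}
K_X^2=p^\eps\,\de\quad\text{and}\quad12\,\chi(\O_X)=p^\eps\,\theta .
\end{equation}

If $n=0$, then $\eps=0$ and $Y=X\otimes_k\ok$ is a normal Gorenstein surface
with $-K_Y$ ample. By Hidaka and Watanabe~\cite{HW} we have $H^1(Y,\O_Y)=0$,
and $Y$ is either a rational surface with at most rational double points, in
which case $K_Y^2\leq9$, or a cone over an elliptic curve. The vertex of such
a cone is a complete intersection only if $K_Y^2\leq4$. Therefore
\begin{equation}\label{normal}
q=0\quad\text{and}\quad K_X^2\leq9\qquad\text{if } n=0 .
\end{equation}

If $n\geq1$, then we apply a theorem of Reid~\cite[Theorem~1.1]{R}, as in
\cite{PW}. It says that a normal projective surface $Y$ over an algebraically
closed field, with an ample Cartier divisor $H$ and a non-zero effective Weil
divisor $D\sim-K_Y-H$, is one of the following:
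\[
\begin{array}{c|c|c|c}
Y & H & D & \de\\ \hline
\PP^2 & R & 2R & 1\\
\PP^2 & 2R & R & 4\\
Y_e\ \ (e\geq2) & eR & 2R & e\\
\Sigma_a\ \ (a\geq0) & \sigma+(a+1)R & \sigma+R & a+2\\
\Sigma_a\ \ (a\geq0) & \sigma+(a+2)R & \sigma & a+4
\end{array}
\]
Here $Y_e=\PP(1,1,e)$ is the cone over the rational normal curve of degree
$e$, and $\Sigma_a$ is the Hirzebruch surface with a section $\sigma$ of
self-intersection $-a$. The letter $R$ denotes the class of a line or of a
ruling. In our situation $D=(p-1)(C_1+\dots+C_n)$.

\begin{prop}\label{B1}
We always have $\de\leq9$. If $n\geq1$, then $p\in\{2,3\}$ and the following
holds.
\begin{enumerate}
\item[(i)] If $p=3$, then $n=1$, and either $Y=\PP^2$ and $\de=1$, or $Y=Y_3$.
\item[(ii)] If $p=2$ and $Y=Y_e$, then either $e=2$ and $n\leq2$, or $e=4$ and
$n=1$.
\item[(iii)] If $\eps>0$ and $Y=\Sigma_a$ with $a\geq1$, then $\de=3$, and
there is a regular del Pezzo surface over $k$ with the same $\eps$ and the
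same $\chi(\O)$, for which $Y=\PP^2$ and $\de=4$.
\end{enumerate}
In particular, if $\eps>0$ then $\de\leq4$.
\end{prop}
\begin{proof}
By \eqref{normal} we may assume that $n\geq1$. As the class of $D$ is
divisible by $p-1$, the table shows that $p\leq3$, and that $p=3$ forces
$n=1$ and $C_1\sim R$ on $\PP^2$ or on a cone. The class group of $Y_e$ is
freely generated by $R$, and its Cartier classes are the multiples of $eR$.
So (i) and (ii) follow from Proposition~\ref{A2}\,(ii).

Let $Y=\Sigma_a$ with $a\geq1$, and let $E\subset X$ be the image of $\sigma$.
As $f^*E$ is supported on $\sigma$, we have $E^2<0$, and moreover
$K_X\cdot E<0$. By adjunction both numbers are equal to
$-h^0(\O_E)=-\chi(\O_E)$. By Castelnuovo's criterion \cite[Theorem~27.1]{L},
the surface $X$ is the blowup of a closed point on a regular projective
surface $X'$, with exceptional curve $E$. This is a del Pezzo surface with
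$\eps'=\eps$, $\chi(\O_{X'})=\chi(\O_X)$ and $K_{X'}^2>K_X^2$, and so
$\de'>\de$. Its model $Y'$ is obtained from $Y$ by contracting $\sigma$, and
so it is a plane or a cone. The cases already treated give $\de'\leq9$, and
even $\de'\leq4$ if $\eps>0$. In the latter case $a+2\leq\de<\de'\leq4$. Hence
$a=1$, $\de=3$, $Y'=\PP^2$ and $\de'=4$.
\end{proof}

\section{The second Chern class of a geometrically non-reduced surface}
\label{C}
\noindent
In this section we assume that $\eps>0$, and we look for a lower bound on
$\theta$. By Proposition~\ref{B1}\,(iii) it will suffice to treat the cases
where $Y$ is $\PP^2$, $\PP^1\times\PP^1$ or a cone. Then $n\in\{1,2\}$.

In order to compute on a smooth surface, we introduce a finite morphism
$g:S\to Y$ of degree $N$. If $Y$ is smooth, it is the identity. If $Y=Y_e$, it
is the morphism
\[
\PP^2\longrightarrow\PP(1,1,e),\qquad(x_0:x_1:x_2)\longmapsto(x_0:x_1:x_2^e),
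\]
which has degree $N=e$ and pulls $R$ back to the class of a line. Thus $S$ is a
plane or a smooth quadric. We denote its hyperplane class by $h$, and write
$\cF(b)$ for $\cF\otimes\O_S(bh)$. By the table in Section~\ref{B}, each of
the divisors
\[
\Ga_i:=g^*C_i
\]
is a line or a possibly degenerate plane conic.

\begin{lem}\label{C1}
Let $\Ga\subset S$ be a line or a plane conic. Let $\cF\neq0$ be a globally
generated coherent sheaf of dimension at most one, whose one-dimensional
support cycle is at most $\Ga$. Then $\chi(\cF)\geq1$.
\end{lem}
\begin{proof}
By adding the generators one at a time, we filter $\cF$ with quotients of the
form $\O_Z$, where $Z$ is a non-empty closed subscheme whose divisorial part
$\Ga'$ is at most $\Ga$. If $\Ga'=0$, then $\chi(\O_Z)$ is the length of $Z$.
Otherwise $\chi(\O_Z)\geq\chi(\O_{\Ga'})=1$.
\end{proof}

Let $V\subseteq S$ be the preimage of $U$. As its complement is finite, the
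direct image of a vector bundle on $V$ is a vector bundle on $S$. We denote by
$\cE_i$ and $\cD_i$ the bundles on $S$ obtained in this way from the pullbacks
of $\Om_{X_i}$ and $\cA_i$. Then $\cE_0=g^*f^*\Om_X$ and $c_1(\cD_i)=\Ga_i$.
From \eqref{four} we get complexes
\[
0\longrightarrow F^*\cD_i\longrightarrow\cE_{i-1}\longrightarrow\cE_i
\longrightarrow\cD_i\longrightarrow0\qquad(1\leq i\leq n).
\]
They are exact on $V$. As the direct image is left exact, they are exact
everywhere at $F^*\cD_i$ and at $\cE_{i-1}$. Let $y_i$ and $z_i$ be the lengths
of the cohomology sheaves at $\cE_i$ and $\cD_i$, respectively. As $F^*$
multiplies $\ch_2$ by $p^2$, we obtain
\begin{equation}\label{step}
\ch_2(\cE_{i-1})=\ch_2(\cE_i)+(p^2-1)\ch_2(\cD_i)+z_i-y_i .
\end{equation}

We now describe the last bundle $\cE_n$. Over $V$ it is an extension of
$g^*\Om_{Y/\ok}$ by $\O^r$. The complement of the vertex in $Y_e$ is the total
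space of a line bundle of degree $e$ on $\PP^1$, and so its cotangent bundle
is an extension of $\O(-eR)$ by $\O(-2R)$. Taking direct images, we find a
filtration of $\cE_n$ whose graded pieces $\cI_j$ are subsheaves of finite
colength in the following bundles $\cB_j$:
\[
\begin{array}{c|c|c|c}
Y & \cB_j & \beta & b\\ \hline
\PP^2 & \O^r,\ \ \Om_{S/\ok} & 3/2 & 2\\
\PP^1\times\PP^1 & \O^r,\ \ \Om_{S/\ok} & 0 & 2\\
Y_e & \O^r,\ \ \O(-2),\ \ \O(-e) & 2+e^2/2 & e
\end{array}
\]
Here $\beta:=\sum\ch_2(\cB_j)$, and $b$ is an integer such that all the
$\cB_j(b)$ are globally generated. If $y\geq0$ denotes the sum of the
colengths, then
\begin{equation}\label{last}
\ch_2(\cE_n)=\beta-y .
\end{equation}

\begin{prop}\label{C2}
The following estimates hold.
\begin{enumerate}
\item[(i)] $\ch_2(\cD_i)\leq\frac12\,\Ga_i^2$ for each $i$.
\item[(ii)] $z_n-y\leq\Ga_n^2+b\,\Ga_n\cdot h$.
\item[(iii)] If $\Ga_1$ is a line, then $z_1\leq\Ga_1^2$.
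\item[(iv)] If $n=1$ and $Y=Y_2$, then $z_1=0$. If $n=1$ and $Y$ is smooth,
then $z_1=y_1=y=0$.
\end{enumerate}
\end{prop}
\begin{proof}
(i)\ \ The sections $dc_{ij}$ define an injection $\O_S^{\rho_i}\to\cD_i$ whose
determinant has the divisor $\Ga_i$. Let $\cQ_i$ be its cokernel. The cokernel
of the dual map $\cD_i^\vee\to\O_S^{\rho_i}$ is globally generated and has the
support cycle $\Ga_i$. So Lemma~\ref{C1} and the Riemann--Roch theorem give
\[
1\leq-\ch_2(\cD_i)-\tfrac12\,K_S\cdot\Ga_i .
\]
As $\chi(\O_{\Ga_i})=1$, we have $-\frac12K_S\cdot\Ga_i=1+\frac12\Ga_i^2$. This
proves (i), and it also shows that
\begin{equation}\label{chiQ}
\chi(\cQ_i)=\ch_2(\cD_i)-\tfrac12\,K_S\cdot\Ga_i\leq\Ga_i^2+1 .
\end{equation}
Since the sections $dc_{ij}$ lift to $\cE_i$, the image $\cQ_i'$ of $\cE_i$ in
$\cQ_i$ has colength $z_i$.

(ii)\ \ The filtration of $\cE_n$ induces a filtration of $\cQ_n'$ whose graded
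pieces are quotients $\cI_j/\cK_j$. The sheaves $(\cB_j/\cK_j)(b)$ are globally
generated, their support cycles are at most $\Ga_n$, and at least one of them
is non-zero. By Lemma~\ref{C1},
\[
\chi(\cQ_n'(b))=\sum\nolimits_j\chi\bigl((\cB_j/\cK_j)(b)\bigr)-y\geq1-y .
\]
On the other hand, $\chi(\cQ_n(b))\leq\Ga_n^2+1+b\,\Ga_n\cdot h$ by
\eqref{chiQ}. The difference $\chi(\cQ_n(b))-\chi(\cQ_n'(b))$ is equal to
$z_n$.

(iii)\ \ As the determinant defines a smooth curve, $\cQ_1$ is a line bundle on
$\Ga_1\cong\PP^1$, and so is its subsheaf $\cQ_1'$. We take $c\in k_1$ as in
Proposition~\ref{A2}\,(iii), and write $dc=\sum\lambda_j\,dc_{1j}$ in
$\Om_{L_1/L}$. If $dc$ had image zero in $\cQ_1$, then the functions
$\lambda_j\in L_1$ would be regular on $S$. So they would belong to
$\ok\cap L_1=k_1$, contrary to the choice of $c$. Thus $\cQ_1'$ has a non-zero
global section, and $\chi(\cQ_1')\geq1$. Now we apply \eqref{chiQ}.

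(iv)\ \ If $Y$ is smooth, then so is $X_1$ over $k_1$, and we may take $U=X$.
If $Y=Y_2$, then $p=2$ and $X_1$ is a local complete intersection. By
Lemma~\ref{A1} the sheaf $\cA_1$ is locally free on all of $X_1$, and so its
pullback to $S$ is $\cD_1$. The surjection from the pullback of $\Om_{X_1}$
onto $\cD_1$ factors through $\cE_1$, and hence $z_1=0$.
\end{proof}

\begin{thm}\label{C3}
Let $X$ be a regular del Pezzo surface with $\eps>0$ and $q>0$. Then $K_X^2$ is
a power of $p$, and
\[
\frac{\chi(\O_X)}{K_X^2}=-\frac13\quad\text{if } p=3,\qquad\qquad
\frac{\chi(\O_X)}{K_X^2}\in\Bigl\{0,\,-\frac14,\,-\frac12\Bigr\}
\quad\text{if } p=2 .
\]
If $q\geq2$, then $Y=\PP^2$ and $\de=1$.
\end{thm}
\begin{proof}
We first assume that $Y$ is a plane, a smooth quadric or a cone. By the
definition of $\theta$ we have $N\theta=\frac32N\de-\ch_2(\cE_0)$. From
\eqref{step}, \eqref{last} and Proposition~\ref{C2}\,(i) we get
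\[
N\theta\geq u-v-z,
\]
where
\[
u:=\tfrac32N\de-\beta,\qquad
v:=\tfrac12(p^2-1)\sum_{i=1}^n\Ga_i^2,\qquad
z:=\sum_{i=1}^nz_i-y .
\]
If $n=2$, then $\Ga_1$ and $\Ga_2$ are lines, and we bound $z$ by adding parts
(iii) and (ii) of Proposition~\ref{C2}. If $n=1$, then we use part (iii) for
$Y_3$, part (ii) for $Y_4$, and part (iv) in the other cases. The
possibilities left by Proposition~\ref{B1} are:
\[
\begin{array}{c|c|c|c|c||c|c|c||c}
p & Y & \de & n & N & u & v & z\leq & N\theta\geq\\ \hline
3 & \PP^2 & 1 & 1 & 1 & 0 & 4 & 0 & -4\\
3 & Y_3 & 3 & 1 & 3 & 7 & 4 & 1 & 2\\ \hline
2 & \PP^2 & 1 & 1 & 1 & 0 & 6 & 0 & -6\\
2 & \PP^2 & 1 & 2 & 1 & 0 & 3 & 1+3 & -7\\
2 & \PP^2 & 4 & 1 & 1 & 9/2 & 3/2 & 0 & 3\\
2 & \PP^1\times\PP^1 & 2 & 1 & 1 & 3 & 3 & 0 & 0\\
2 & \PP^1\times\PP^1 & 2 & 2 & 1 & 3 & 0 & 0+2 & 1\\
2 & \PP^1\times\PP^1 & 4 & 1 & 1 & 6 & 0 & 0 & 6\\
2 & Y_2 & 2 & 1 & 2 & 2 & 6 & 0 & -4\\
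2 & Y_2 & 2 & 2 & 2 & 2 & 3 & 1+3 & -5\\
2 & Y_4 & 4 & 1 & 4 & 14 & 6 & 12 & -4
\end{array}
\]
By \eqref{basic} the hypothesis $q>0$ means that $\theta\leq0$. This excludes
the fifth row and hence, by Proposition~\ref{B1}\,(iii), also the surfaces
$\Sigma_a$ with $a\geq1$.

If $p=3$, then only the first row remains. There Proposition~\ref{C2}\,(iv)
gives the equality
\[
\theta=-8\ch_2(\cD_1)=8\,c_2(\cD_1)-4 .
\]
As $-4\leq\theta\leq0$, we conclude that $\theta=-4$.

If $p=2$, then \eqref{basic} shows that $\theta$ is divisible by $3$. So in the
two rows with $\de=1$ we have $\theta\in\{0,-3,-6\}$. In the other rows
$\theta>-3$, and therefore $\theta=0$.

In all these cases $\de$ is a power of $p$, and by \eqref{basic} the ratio
$\chi(\O_X)/K_X^2$ is equal to $\theta/(12\,\de)$.
\end{proof}

\section{Del Pezzo surfaces constructed as generic fibres}
\label{D}
\noindent
Torsors under infinitesimal group schemes have been applied to del Pezzo
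surfaces in \cite{Ma}, \cite{BM} and \cite{T3}. Such a torsor is usually
singular. The following one is regular, because it is the generic fibre of a
function on a regular threefold.

\begin{prop}\label{D1}
If $X$ is a regular del Pezzo surface with $q>0$ in characteristic $p$, then
there is a regular del Pezzo surface $X'$ over a field of characteristic $p$
such that
\[
K_{X'}^2=p\,K_X^2\quad\text{and}\quad\chi(\O_{X'})=p\,\chi(\O_X).
\]
In particular, the irregularity of $X'$ is again positive.
\end{prop}
\begin{proof}
We choose $k$ as in Section~\ref{A}. By Section~\ref{B} we have
$H^1(Y,\O_Y)=0$, and so $H^1(X_n,\O_{X_n})=0$. The $p^n$-th power map of $\O_X$
factors through $\O_{X_n}$. Hence the Frobenius map of $H^1(X,\O_X)$ is
nilpotent, and it kills a non-zero class. We represent this class by a cocycle
$(g_{ij})$ on an affine open covering $(U_i)$, and write $g_{ij}^p=a_i-a_j$
with $a_i\in\O_X(U_i)$.

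Let $T\to X$ be the $\G_a$-torsor with fibre coordinates $w_i$ glued by
$w_i=w_j+g_{ij}$. It is a regular integral threefold, on which the functions
$w_i^p-a_i$ glue to a morphism $t:T\to\A^1_k$. Let $X'$ be the generic fibre of
$t$. It is regular and integral, and it is finite and flat of degree $p$ over
$X\otimes_kk(t)$, with local equations
\[
w_i^p=a_i+t .
\]
As $X'$ is a principal divisor in $T\otimes_kk(t)$, and as $\Om_{T/X}$ is
trivial, $K_{X'}$ is the pullback of $K_X$. So $-K_{X'}$ is ample and, over
$k(t)$, we have $K_{X'}^2=p\,K_X^2$. The filtration of $\O_{X'}$ by the degree
in $w_i$ has $p$ graded pieces, each isomorphic to $\O_X\otimes_kk(t)$. This
gives the Euler characteristic.

It remains to check that $H^0(X',\O_{X'})=k(t)$. Suppose that a global function
has the local expressions $\sum_{l=0}^mb_{il}w_i^l$, where $1\leq m\leq p-1$ and
the leading coefficients are non-zero. These leading coefficients glue to a
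non-zero constant $b\in k(t)$, and the next ones satisfy
$b_{j,m-1}-b_{i,m-1}=m\,b\,g_{ij}$. Then $(g_{ij})$ is a coboundary over $k(t)$,
and hence over $k$, a contradiction.
\end{proof}

To obtain surfaces to which this applies, we divide by foliations that involve
the derivations of the base field. The construction is related to those of
Moret-Bailly~\cite{MB} and Maddock~\cite{Ma}.

Let $P$ be a smooth projective rational surface over $\FF_p$, and let
$W:=P\times\A^s$. We denote the coordinates of $\A^s$ by $t_1,\dots,t_s$, and
write $\partial_j:=\partial/\partial t_j$. Let $\cG\subset T_W$ be a subbundle
of rank $\rho$, closed under Lie brackets and $p$-th powers. Both closure
conditions can be checked on a dense open subset. By \cite{E} the functions
killed by $\cG$ define a smooth variety $W/\cG$, and the morphism $W\to W/\cG$
is finite and flat of degree $p^\rho$, with sheaf of relative differentials
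$\cG^\vee$.

The functions $t_1^p,\dots,t_s^p$ define a projective morphism
$W/\cG\to\A^s$. Its generic fibre $X$ is a regular surface over
$k:=\FF_p(t_1^p,\dots,t_s^p)$, which is covered by $P\otimes k'$, where
$k':=\FF_p(t_1,\dots,t_s)$. The field $H^0(X,\O_X)$ consists of the elements of
$k'$ killed by $\cG$. By \eqref{four} the pullback of $-K_X$ is
\[
H=-K_P+(p-1)\,c_1(\cG).
\]
As $[k':k]=p^s$, we deduce from \eqref{noether}, \eqref{four} and the
projection formula that
\begin{equation}\label{examples}
\begin{aligned}
K_X^2&=p^{s-\rho}\,H^2,\\
12\,\chi(\O_X)&=p^{s-\rho}\,
\bigl(\tfrac32H^2-\ch_2(\Om_P)-(p^2-1)\ch_2(\cG)\bigr).
\end{aligned}
\end{equation}

\begin{prop}\label{D2}
There is a regular del Pezzo surface with $(K_X^2,q)=(3,2)$ in characteristic
$3$. There are regular del Pezzo surfaces with $(K_X^2,q)$ equal to $(2,2)$,
$(4,2)$, $(16,0)$ and $(12,0)$ in characteristic $2$.
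\end{prop}
\begin{proof}
In the first four cases $P=\PP^2$, with homogeneous coordinates $x_0,x_1,x_2$
and affine coordinates $\xi=x_1/x_0$ and $\eta=x_2/x_0$.

(i)\ \ Let $p=3$ and $s=2$, and let $\cG\cong\O(-1)$ be generated by the section
\[
x_0^2\,\partial/\partial x_1+x_1\,\partial_1+x_2\,\partial_2
\]
of $T_W(1)$. It has no zeros, because its first term does not vanish at
$(1:0:0)$. On the affine chart it is the derivation
$\partial/\partial\xi+\xi\,\partial_1+\eta\,\partial_2$, whose third power kills
$\xi,\eta,t_1,t_2$ and is therefore zero. Here $H$ is the class of a line and
$\ch_2(\cG)=\frac12$. By \eqref{examples} we get $K_X^2=3$ and $\chi(\O_X)=-1$.

(ii)\ \ Let $p=2$ and $s=2$, and let $\cG\cong\O(-2)$ be generated by
\[
x_0^3\,\partial/\partial x_1+x_1^2\,\partial_1+x_2^2\,\partial_2 .
\]
Again there are no zeros, and the square of
$\partial/\partial\xi+\xi^2\partial_1+\eta^2\partial_2$ is zero. Here $H$ is the
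class of a line and $\ch_2(\cG)=2$. So $K_X^2=2$ and $\chi(\O_X)=-1$.

(iii)\ \ Let $p=2$ and $s=4$, and let $\cG\cong\O(-1)^2$ be generated by
\[
x_0\,\partial_1+x_1\,\partial_2+x_2\,\partial_3\quad\text{and}\quad
x_0\,\partial_2+x_1\,\partial_3+x_2\,\partial_4 .
\]
These sections are independent at each point. On the affine chart they commute
and have square zero. Here $H$ is the class of a line and $\ch_2(\cG)=1$. So
$K_X^2=4$ and $\chi(\O_X)=-1$.

(iv)\ \ Let $p=2$ and $s=3$, and let $\cG\cong\O(-1)$ be generated by
$x_0\,\partial_1+x_1\,\partial_2+x_2\,\partial_3$. Here $H$ is the class of a
conic and $\ch_2(\cG)=\frac12$. So $K_X^2=16$ and $\chi(\O_X)=1$.

(v)\ \ Let $P$ be the blowup of $\PP^2$ at a rational point, with exceptional
curve $\sigma$, and let $h$ be the pullback of the class of a line. We take the
same $p$, $s$ and generator as in (iv), so that $\cG\cong\O(-h)$. Then
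$H=2h-\sigma$ is ample with $H^2=3$, and $\ch_2(\Om_P)=0$. So $K_X^2=12$ and
$\chi(\O_X)=1$.

In each case $H$ is ample. By comparing the coefficients of the monomials in
$x_0,x_1,x_2$, we see that an element of $k'$ killed by $\cG$ is killed by all
the $\partial_j$. Thus $H^0(X,\O_X)=k$, and $X$ is a regular del Pezzo surface
with $q=1-\chi(\O_X)$.
\end{proof}

\noindent
\textbf{Remark.}
The inequality $q\geq\frac16(p^2-1)K_X^2$ for irregular surfaces, which goes
back to \cite{Ma} and is used in \cite{BM} for geometrically integral ones,
fails for the surface in (i). Its proof requires that a covering of degree $p$
enlarges the field of constants by a degree of at most $p$. This is true if $X$
is geometrically integral. In (i), however, the covering $\PP^2_{k'}\to X$ has
degree $3$, while $[k':k]=9$.

\section{The numerical invariants of del Pezzo surfaces and fibrations}
\label{E}
\noindent
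We can now combine the restrictions of Sections~\ref{B} and~\ref{C} with the
constructions of Section~\ref{D}.

\begin{thm}\label{E1}
Let $p$ be zero or a prime. A pair of integers $(d,q)$ is equal to
$(K_X^2,h^1(\O_X))$ for a regular del Pezzo surface $X$ over some field of
characteristic $p$ if and only if one of the following holds:
\begin{enumerate}
\item[(i)] $q=0$ and $1\leq d\leq9$;
\item[(ii)] $p=2$, $q=0$ and $d\in\{12,16\}$;
\item[(iii)] $p=2$, and $(d,q)$ is equal to $(2^m,1)$, $(2^{m+1},2^m+1)$ or
$(2^{m+2},2^m+1)$ for some $m\geq0$;
\item[(iv)] $p=3$ and $(d,q)=(3^{m+1},3^m+1)$ for some $m\geq0$.
\end{enumerate}
\end{thm}
\begin{proof}
In characteristic zero a regular surface is smooth, and the statement is
classical. So let $p>0$, and let $X$ be a regular del Pezzo surface with
invariants $(d,q)$.

We first assume that $q=0$. If $\eps=0$, then $d=\de\leq9$ by
Proposition~\ref{B1}. Let $\eps>0$. By \eqref{basic} we have $12=p^\eps\theta$,
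and so $p^\eps\in\{2,3,4\}$. If $p=3$, then $\de\leq3$ and $d\leq9$. If $p=2$,
then $\de\leq4$, and so $d=2^\eps\de$ is at most $8$ or is equal to $12$ or
$16$.

Now we assume that $q>0$. By applying Proposition~\ref{D1} repeatedly, we obtain
an irregular surface $X'$ with
\[
K_{X'}^2=p^l\,d>9\quad\text{and}\quad\chi(\O_{X'})=p^l\,(1-q)
\]
for some $l\geq0$. By \eqref{basic} and the bound $\de'\leq9$, its thickening
exponent is positive. So $p\in\{2,3\}$, and Theorem~\ref{C3} applies to $X'$. It
shows that $d$ is a power of $p$, that $q-1=d/3$ if $p=3$, and that
$q-1\in\{0,d/4,d/2\}$ if $p=2$. As $q$ is an integer, we are in case (iii) or
(iv).

Conversely, the pairs in (i) are realized by smooth surfaces, and those in (ii)
by Proposition~\ref{D2}. In (iii) and (iv) the pairs with $m=0$ are $(1,1)$,
$(2,2)$, $(4,2)$ and $(3,2)$. The first one is realized by Maddock's regular del
Pezzo surface of degree one and irregularity one in characteristic
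two~\cite{Ma}, and the others by Proposition~\ref{D2}. In each of the four
series, Proposition~\ref{D1} leads from $m$ to $m+1$.
\end{proof}

\begin{cor}\label{E2}
In characteristic $p\in\{2,3\}$ every regular del Pezzo surface satisfies
\[
h^1(\O_X)\leq1+K_X^2/p ,
\]
and equality is attained in each of the degrees $p,p^2,p^3,\dots$. If
$h^1(\O_X)=0$, then $K_X^2\leq9$ for $p=3$ and $K_X^2\leq16$ for $p=2$, and
both bounds are attained.
\end{cor}

We finally translate the theorem into the language of fibrations.

\begin{cor}\label{E3}
Let $k_0$ be an algebraically closed field of characteristic $p$. Consider the
projective morphisms $\phi:T\to B$ of smooth varieties over $k_0$, of relative
dimension two, such that $\phi_*\O_T=\O_B$ and $-K_T$ is $\phi$-ample. Let $d$
be the intersection number of $K_T^2$ with a general fibre, and let $q$ be the
generic rank of $R^1\phi_*\O_T$. Then the pairs $(d,q)$ that occur are exactly
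those listed in Theorem~\ref{E1}.
\end{cor}
\begin{proof}
The generic fibre of $\phi$ is a regular del Pezzo surface over $k_0(B)$ with
the invariants $(d,q)$. Conversely, a regular del Pezzo surface descends to a
finitely generated field. As the prime field is perfect, the surface then
spreads out to a projective morphism of smooth schemes over the prime field.
After shrinking the base, this morphism is flat and satisfies the two
conditions on $\phi$. We extend the constants to $k_0$ and restrict to a
connected component of the base.
\end{proof}

\begin{thebibliography}{Mat}

\bibitem[BS]{BS} H.~Bedoya and K.-O.~St\"ohr, \textit{An algorithm to calculate
discrete invariants of singular primes in function fields}, J. Number Theory
\textbf{27} (1987).

\bibitem[BM]{BM} F.~Bernasconi and G.~Martin, \textit{Bounding geometrically
integral del Pezzo surfaces}, Forum Math. Sigma \textbf{12} (2024).

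\bibitem[E]{E} T.~Ekedahl, \textit{Foliations and inseparable morphisms}, in:
Algebraic Geometry, Bowdoin 1985, Proc. Sympos. Pure Math. \textbf{46}, Part~2,
Amer. Math. Soc., 1987.

\bibitem[F]{F} W.~Fulton, \textit{Intersection Theory}, 2nd ed., Springer, 1998.

\bibitem[HW]{HW} F.~Hidaka and K.~Watanabe, \textit{Normal Gorenstein surfaces
with ample anti-canonical divisor}, Tokyo J. Math. \textbf{4} (1981).

\bibitem[JW]{JW} L.~Ji and J.~Waldron, \textit{Structure of geometrically
non-reduced varieties}, Trans. Amer. Math. Soc. \textbf{374} (2021).

\bibitem[KN]{KN} T.~Kimura and H.~Niitsuma, \textit{On Kunz's conjecture},
J. Math. Soc. Japan \textbf{34} (1982).

\bibitem[L]{L} J.~Lipman, \textit{Rational singularities, with applications to
algebraic surfaces and unique factorization}, Publ. Math. IH\'ES \textbf{36}
(1969).

\bibitem[Ma]{Ma} Z.~Maddock, \textit{Regular del Pezzo surfaces with
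irregularity}, J. Algebraic Geom. \textbf{25} (2016).

\bibitem[Mat]{Mat} H.~Matsumura, \textit{Commutative Ring Theory}, Cambridge
University Press, 1986.

\bibitem[MB]{MB} L.~Moret-Bailly, \textit{Familles de courbes et de
vari\'et\'es ab\'eliennes sur $\PP^1$}, Ast\'erisque \textbf{86} (1981).

\bibitem[PW]{PW} Zs.~Patakfalvi and J.~Waldron, \textit{Singularities of general
fibers and the LMMP}, Amer. J. Math. \textbf{144} (2022).

\bibitem[R]{R} M.~Reid, \textit{Nonnormal del Pezzo surfaces}, Publ. Res. Inst.
Math. Sci. \textbf{30} (1994).

\bibitem[Sc]{Sc} S.~Schr\"oer, \textit{Weak del Pezzo surfaces with
irregularity}, Tohoku Math. J. \textbf{59} (2007).

\bibitem[SS]{SS} A.~Simarra Ca\~nate and K.-O.~St\"ohr, \textit{Fibrations by
non-smooth projective curves of arithmetic genus two in characteristic two},
J. Pure Appl. Algebra \textbf{220} (2016).

\bibitem[T1]{T1} H.~Tanaka, \textit{Invariants of algebraic varieties over
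imperfect fields}, Tohoku Math. J. \textbf{73} (2021).

\bibitem[T2]{T2} H.~Tanaka, \textit{Boundedness of regular del Pezzo surfaces
over imperfect fields}, Manuscripta Math. \textbf{174} (2024).

\bibitem[T3]{T3} H.~Tanaka, \textit{Unboundedness of regular del Pezzo surfaces
over imperfect fields}, preprint, 2026, arXiv:2611.24087.

\end{thebibliography}

\end{document}
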